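# Optimal Convergence Rates of Saddle-point Searches with Limited Memory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how fast a local search for a nondegenerate index-$k$ saddle point in $\mathbb R^d$ can converge with $S$ bits of working memory. For a bound $\kappa$ on the Hessian condition number and $d\to\infty$, the best worst-case contraction factor per gradient evaluation has three regimes. It is $\sqrt{(\kappa-1)/(\kappa+1)}$ for $d\ll S\ll k^2$. It is $(\sqrt\kappa-1)/(\sqrt\kappa+1)$ for $d+k^2\ll S\ll d^2$. It is $2^{-(2+o(1))S/d^2}$ for $S\gg d^2$ and $k=o(d)$. The lower ends of the first two ranges include polylogarithmic factors. The impossibility results cover all randomized methods, exact oracles and arbitrarily long runs. The middle factor is attained by a new method that stores no eigenvectors and controls the unstable subspace by feedback on $k$ coordinates. The results extend to Hessian spectra in any finite union of intervals, and they limit what a preconditioner of a given size can achieve.

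## 1 Introduction

Saddle points organize an energy landscape. Those of index one govern transitions between metastable states, and those of higher index are used to construct solution landscapes [21]. The energies often come from discretized field theories. A search is then limited both by the number of gradient evaluations and by the amount of curvature information that fits in memory.

High-index saddle dynamics (HiSD) [22] tracks $k$ Hessian eigenvectors and reflects the gradient along them. Its local contraction factor is $1-O(1/\kappa)$ [10], and momentum improves this to $1-O(1/\sqrt\kappa)$ [11]. Rescaling the unstable directions removes the influence of small negative eigenvalues [24]. Most recently, Yin, Zhang and Zhang [23] combined a Newton step on the unstable subspace with BFGS on the stable one. Under a condition on the projected steps, they proved local $Q$-superlinear convergence of the version that stores a $d\times d$ matrix. They give no rate for the limited-memory version, which converges linearly in their polynomial example.

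These developments raise two questions. Must a search store the unstable subspace to reach the accelerated rate? Can it exceed that rate without storing a full matrix?

Existing lower bounds do not answer them. The bounds for gradient and matrix–vector algorithms [5, 6, 14, 16] apply only while the number of queries is below the dimension, after which an unrestricted method knows the Hessian. The memory–query tradeoffs [12, 13] that followed the question of Woodworth and Srebro [20] use nonsmooth objectives. The bound in [15] concerns random measurements that the algorithm cannot choose. Greenbaum [8] explained how finite precision slows conjugate gradients, but that analysis concerns one algorithm.

We answer both questions in the negative and find the optimal rate in each regime. The main contributions are as follows.

1. We construct a coordinate-feedback method with $O((d+k^2)\log^3d)$ bits of memory. After $O(k\log^2d)$ gradient evaluations of set-up, it converges at a rate arbitrarily close to the Chebyshev rate of the positive spectrum alone.
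2. We prove that with $o(k^2)$ bits no method exceeds the Chebyshev rate of the whole indefinite spectrum. Up to logarithms, the memory needed for acceleration is thus $d+k^2$, whereas storing the eigenvectors takes $kd$.
3. We prove that with $o(d^2)$ bits no method exceeds the rate of the coordinate-feedback method. With more memory and $k=o(d)$, the number of correct bits gained per evaluation is asymptotically the number of bits stored per Hessian entry.

Several ingredients have precedents. The union bound over memory states is the method of Borodin and Cook [4], applied to linear algebra by Abrahamson [1]. Conditioning Gaussian or Haar matrices on adaptive queries is standard [5, 6]. Stabilizing a steady state through a few variables goes back to recursive projection [17] and feedback control [2, 3]. Our coordinate selection adapts the exchange argument of Gu and Eisenstat [9]. The main new tool is a negative-moment estimate for residuals, with the exact exponential rate, for periodic Jacobi matrices with Haar couplings.

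Section 2 defines the model, Section 3 presents the method, and Section 4 proves the optimal rates. Section 5 concludes, and Appendix A contains the proofs of the technical lemmas.

## 2 Preliminaries

### 2.1 Local searches with bounded memory

Fix $M>0$ and $\Sigma=\Sigma_-\cup\Sigma_+$, where $\Sigma_-\subset(-\infty,0)$ and $\Sigma_+\subset(0,\infty)$ are nonempty finite unions of nondegenerate compact intervals. Let $\mu$ and $L$ be the least and greatest values of $|\lambda|$ on $\Sigma$, and let $\kappa=L/\mu$. Constants may depend on $\Sigma$ and on other fixed data, but never on $d$, $k$ or $S$. Norms are Euclidean or spectral unless marked, and $\log$ is the natural logarithm.

A *problem* is an energy $E\in C^2(\mathbb R^d)$ with $M$-Lipschitz Hessian, together with a critical point $x^*$. The matrix $H=\nabla^2E(x^*)$ has spectrum in $\Sigma$ and exactly $k$ negative eigenvalues. An oracle *call* returns either $(E(x),\nabla E(x))$ or $\nabla^2E(x)v$, exactly.

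No convergent method can keep its answer in a fixed number of bits. As is usual in space complexity, we therefore do not charge for the correct digits already produced. A *state* is a triple $(\ell,y,z)$ consisting of

- an integer *level* $\ell$;
- an *anchor* $y\in2^{-\ell}\mathbb Z^d$;
- a working memory $z\in\{0,1\}^S$.

The state is *valid* if $\|y-x^*\|_\infty\le2^{-\ell}$.

**Definition 2.1.** An *$(S,T)$-method* consists of a starting level $\ell_0$ and a measurable randomized transition rule. In each iteration it reads the state and makes between $1$ and $T$ adaptively chosen calls. It then computes without restriction and writes a new state whose level is not smaller. Started from any valid state of level $\ell_0$ with $z=0$, it must remain valid almost surely.

The rule and $\ell_0$ may depend on all the parameters. Iterates need not equal the anchor, since their offsets from it can be kept in $z$.

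Let $N(\ell)$ be the number of calls made until the level is at least $\ell$. The *rate* of a method is
$$
R=\inf\ \liminf_{\ell\to\infty}\frac{\ell\log2}{\mathbb E\,N(\ell)},
$$
where the infimum is over problems and starting states. Thus $e^{-R}$ is the worst-case contraction factor per call. We write $R^*(d,k,S)$ for the supremum of the rates of $(S,1)$-methods.

### 2.2 Polynomial iterations and periodic Jacobi matrices

Let $K\not\ni0$ be a finite union of nondegenerate compact intervals. Its *Chebyshev rate* is
$$
\gamma(K)=-\lim_{q\to\infty}\frac1q\log\min\Big\{\max_K|P|:\ \deg P\le q,\ P(0)=1\Big\}.
$$
This is the value at $0$ of the Green function of $K$ with pole at infinity [7]. For the spectral class used in [23],
$$
e^{-\gamma([-L,-\mu]\cup[\mu,L])}=\sqrt{\frac{\kappa-1}{\kappa+1}},
\qquad
e^{-\gamma([\mu,L])}=\frac{\sqrt\kappa-1}{\sqrt\kappa+1}. \tag{2.1}
$$

We use the following classical result [18, Sects. 5.4–5.6].

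**Fact 2.2.** For every $\eta>0$ there is a periodic Jacobi operator on $\ell^2(\mathbb Z)$,
$$
(\mathcal J\psi)_i=\alpha_{i-1}\psi_{i-1}+\beta_i\psi_i+\alpha_i\psi_{i+1},\qquad\alpha_i>0,
$$
with $\operatorname{spec}\mathcal J\subset K$ and $\gamma_{\mathcal J}:=\gamma(\operatorname{spec}\mathcal J)\le\gamma(K)+\eta$. The recurrence $\mathcal J\psi=0$ has two independent real solutions $\psi_i=e^{\pm\gamma_{\mathcal J}i}\varphi_i^\pm$, where $\varphi^\pm$, $\alpha$ and $\beta$ have a common period $p\ge3$.

To obtain this form, shrink the intervals slightly and then enlarge them to a set with rational harmonic measures. Such a set is a periodic spectrum, and the Floquet exponent equals its Green function.

For the two sets in (2.1) no approximation is needed. For the first, take $\beta_i=0$ and let $\alpha_i$ alternate between $(L\pm\mu)/2$. For the second, take $\beta_i=(L+\mu)/2$ and $\alpha_i=(L-\mu)/4$.

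## 3 Coordinate-feedback saddle search

A polynomial that is small on $\Sigma_+$ damps the stable components of the error but may amplify the unstable ones. We remove the latter by observing $k$ coordinates of the gradient and correcting the same coordinates of the iterate. We first treat the linear equation $Hx=b$.

### 3.1 Feedback correction on the unstable subspace

Let $\Pi$ be the negative spectral projector of $H$. For a set $\mathcal I$ of $k$ coordinates, let $W$ consist of the corresponding columns of the identity. Fix a real polynomial $P(\lambda)=1-\lambda Q(\lambda)$ of degree at most $q$ with $\theta:=\max_{\Sigma_+}|P|<1$. Define the $k\times k$ matrices
$$
A=W^\top\Pi W,\qquad G=W^\top\Pi HW,\qquad F_i=W^\top(I-\Pi)P(H)^iHW.
$$

**Algorithm 1** (one feedback cycle). Given $b$, set $x_0=0$. For $t=0,\dots,J-1$:

1. Compute $r_t=b-Hx_t$.
2. Set $u_t=G^{-1}\big(W^\top r_t+\sum_{j<t}F_{t-j}u_j\big)$.
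3. Set $\tilde x_t=x_t+Wu_t$ and compute $\tilde r_t=b-H\tilde x_t$.
4. Set $x_{t+1}=\tilde x_t+Q(H)\tilde r_t$.

Return $x_J$.

A cycle uses at most $J(q+1)$ products with $H$ and keeps $O(1)$ vectors of length $d$. The sum in step 2 cancels the effect of the earlier corrections on the stable subspace.

**Proposition 3.1.** If $A\succeq\delta I$ with $0<\delta\le1$, then
$$
\|b-Hx_J\|\le CJ\delta^{-3/2}\theta^J\|b\|,
$$
where $C$ depends only on $P$ and $\Sigma$.

*Proof.* We have $-G\succeq\mu A$, so $\|G^{-1}\|\le(\mu\delta)^{-1}$. Every $v\in\operatorname{Ran}\Pi$ satisfies $\|v\|\le\delta^{-1/2}\|W^\top v\|$.

From $r_{t+1}=P(H)(r_t-HWu_t)$ we obtain
$$
(I-\Pi)r_t=P(H)^t(I-\Pi)b-\sum_{j<t}(I-\Pi)P(H)^{t-j}HWu_j. \tag{3.1}
$$
Consequently,
$$
Gu_t=W^\top\Pi r_t+e_t,\qquad e_t:=W^\top P(H)^t(I-\Pi)b,\qquad\|e_t\|\le\theta^t\|b\|.
$$
It follows that $W^\top\Pi\tilde r_t=-e_t$, and so $\|\Pi\tilde r_t\|\le\delta^{-1/2}\theta^t\|b\|$. Since $r_{t+1}=P(H)\tilde r_t$, this gives, for all $t$,
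$$
\|\Pi r_t\|\le C\delta^{-1/2}\theta^t\|b\|,\qquad\|u_t\|\le C\delta^{-3/2}\theta^t\|b\|.
$$
Substituting the second bound in (3.1) with $t=J$ completes the proof. ∎

### 3.2 Selection of the coordinates

The projector can be applied without storing it, because
$$
\Pi=\frac12I-\frac H{2L}\sum_{j\ge0}4^{-j}\binom{2j}j\Big(I-\frac{H^2}{L^2}\Big)^j. \tag{3.2}
$$
Here $\|I-H^2/L^2\|\le1-\kappa^{-2}$. Horner's rule therefore applies $\Pi$ to accuracy $2^{-w}$ with $O(w)$ products and $O(1)$ vectors, at a precision of $O(w+\log d)$ bits.

**Lemma 3.2.** Let $\delta=1/(100d^2(k+1))$. A set $\mathcal I$ with $A\succeq\delta I$ can be found with an expected $O(k\log d)$ applications of $\Pi$, each to accuracy $d^{-O(1)}$. The procedure stores $O(1)$ vectors and $O(k^2)$ further numbers.

*Proof.* Write $\Pi=UU^\top$, where $U$ has $k$ orthonormal columns and rows $a_i^\top$. The matrix $B=\delta I+\sum_{i\in\mathcal I}a_ia_i^\top$ has the same eigenvalues as $\delta I+A$. Hence $\delta^k\le\det B\le2^k$.

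Start from any $\mathcal I$, and suppose that $\lambda_{\min}(A)<2\delta$. Draw a random sign vector $g$, put $\hat g=U^\top g$, and compute
$$
v=UB^{-1}\hat g=\delta^{-1}\big(\Pi-\Pi W(\delta I+A)^{-1}W^\top\Pi\big)g.
$$
Choose $j$ with $v_j^2\ge\|v\|^2/(2d)$. Using Cauchy–Schwarz twice and $\|\hat g\|^2\le d$, we get
$$
a_j^\top B^{-1}a_j\ge\frac{v_j^2}{\hat g^\top B^{-1}\hat g}
\ge\frac{\hat g^\top B^{-2}\hat g}{2d\,\hat g^\top B^{-1}\hat g}
\ge\frac{\hat g^\top B^{-1}\hat g}{2d^2}.
$$
By the Paley–Zygmund inequality, with probability at least $1/12$ the squared component of $\hat g$ along a lowest eigenvector of $B$ is at least $1/2$. The right side is then at least $1/(12d^2\delta)>8(k+1)$.

In that event $j\notin\mathcal I$, and adding $j$ multiplies $\det B$ by more than $8(k+1)$. For the enlarged matrix $B'$, the $k+1$ numbers $a_i^\top B'^{-1}a_i$ sum to at most $k$. Deleting a suitable index therefore loses a factor of at most $k+1$. Thus some exchange involving $j$ gains a factor of more than $8$.

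We compute the $j$th column of $\Pi$ and make the best such exchange if it gains a factor of at least $4$. We repeat until $\lambda_{\min}(A)\ge3\delta/2$. Every test has constant-factor slack, so accuracy $d^{-O(1)}$ suffices. The bounds on $\det B$ allow only $O(k\log d)$ exchanges. ∎

### 3.3 Finite-precision iteration

The next lemma transfers linear procedures to nonlinear energies and finite memory.

**Lemma 3.3.** Suppose a linear procedure maps each $b$ to a vector $x$ with $\|b-Hx\|\le\vartheta\|b\|$. Suppose it uses $n=O(\log d)$ products with $H$ and $O(n)$ linear operations of norm $d^{O(1)}$. Assume that
$$
\Delta:=\Big\lfloor\log_2\frac1{12\kappa\vartheta\sqrt d}\Big\rfloor\ge1,
$$
and put $w=C(\log^2d+\log(1/\vartheta))$ with $C$ large. If $\ell_0$ is large enough, the procedure raises any level $\ell\ge\ell_0$ by $\Delta$. It uses $n+2$ gradient calls, one per iteration, and $O(w)$ bits per stored number. The last call certifies the new anchor.

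*Proof.* Take $b=-\nabla E(y)$, so that $\|b\|\le2L\sqrt d\,2^{-\ell}$. Replace each product $Hv$ by $\nabla E(y+v)-\nabla E(y)$. Round vectors to multiples of $2^{-\ell-w}$ and coefficients to multiples of $2^{-w}$.

All vectors have norm at most $e^{O(\log^2d)}2^{-\ell}$, and errors are amplified by at most $e^{O(\log^2d)}$. The nonlinear errors are at most $Me^{O(\log^2d)}4^{-\ell}$, which is below the rounding error for large $\ell_0$. Hence the computed $x$ satisfies
$$
\|\nabla E(y+x)\|\le3L\vartheta\sqrt d\,2^{-\ell}\le\tfrac\mu4\,2^{-\ell-\Delta}.
$$
The last call checks this bound. Near $x^*$ we have $\|\nabla E(x')\|\ge\frac\mu2\|x'-x^*\|$, so the bound implies $\|y+x-x^*\|\le2^{-\ell-\Delta-1}$. Rounding $y+x$ gives a valid anchor of level $\ell+\Delta$. ∎

**Theorem 3.4 (Acceleration without eigenvectors).** Fix $0<\eta<\gamma(\Sigma_+)$. For all $1\le k<d$ there is an $(S,1)$-method, using only gradients, with $S\le C(d+k^2)\log^3d$ and
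$$
\mathbb E\,N(\ell)\le Ck\log^2d+\frac{(\ell-\ell_0)\log2}{\gamma(\Sigma_+)-\eta}\qquad(\ell\ge\ell_0).
$$

*Proof.* Choose $q$ and $P$ with $\log(1/\theta)\ge(q+1)(\gamma(\Sigma_+)-\eta/2)$. Take $\delta$ from Lemma 3.2 and $J=\lceil C\log d\rceil$. By Proposition 3.1 and Lemma 3.3, a cycle uses at most $J(q+1)+2$ calls and gains $\Delta$ levels, where
$$
\Delta\log2\ge J\log(1/\theta)-O(\log d+\log J).
$$
For large $C$, this is at least $\gamma(\Sigma_+)-\eta$ per call. The precision is $w=O(\log^2d)$.

The set-up is done once, using gradient differences at the initial anchor. Their nonlinear errors are negligible for large $\ell_0$. Selecting $\mathcal I$ takes $O(k\log^2d)$ calls in expectation. By (3.2), one column of each of $G,F_1,\dots,F_J$ can be obtained to accuracy $2^{-w}$ with $O(w+Jq)$ calls in total. The tables occupy $O(Jk^2w)$ bits and the vectors occupy $O(dw+Jkw)$ bits. ∎

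## 4 Optimal Local Convergence Rates

### 4.1 Setting

The converse bounds use only quadratic energies. Let $H$ be a random symmetric $D\times D$ matrix with $D\le d$. We call $H$ *admissible* if, for some fixed diagonal matrix $H_0$, the $d\times d$ matrix $H\oplus H_0$ almost surely has spectrum in $\Sigma$ and index $k$.

Let $b$ be uniform in the unit ball of $\mathbb R^D$ and independent of $H$. A *strategy* sees $b$ and computes products $Hv_1,Hv_2,\dots$. It may be adaptive and randomized, and it has unlimited memory. Its residuals are
$$
\rho_j=\operatorname{dist}\big(b,\operatorname{span}\{Hv_1,\dots,Hv_j\}\big),\qquad1\ge\|b\|=\rho_0\ge\rho_1\ge\cdots.
$$

### 4.2 Technical lemmas

The first lemma turns estimates for fewer than $D$ products into a bound for runs of any length. The other two supply those estimates. All three are proved in Appendix A.

**Lemma 4.1 (From moments to rates).** Let $H$ be admissible, and let $a>0$ and $\Xi\ge0$. Let $r\ge1$ and $\tau\ge T$ be integers with $r\tau\le d$. Suppose that every strategy satisfies
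$$
\mathbb E\prod_{i=1}^r\rho_{i(\tau+2)}^{-a}\le e^\Xi.
$$
Put $\Lambda=\sum_{i=1}^r(i\tau-T)$. If $a\Lambda>1$, every $(S,T)$-method has
$$
R\le\frac{\Xi+S\log2+Cd}{a\Lambda-1}.
$$
This holds even if the method need only work on quadratics and its initial memory is an arbitrary function of the problem.

**Lemma 4.2 (Chebyshev moment bound).** Fix $\mathcal J$ and $p$ as in Fact 2.2. There are $C,\eta_0>0$ with the following property. For every $D=pm$ there is a random symmetric $D\times D$ matrix, with spectrum in $\operatorname{spec}\mathcal J$ and nonrandom index, such that every strategy satisfies
$$
\mathbb E\,\rho_n^{-a}\le\exp\big(an(\gamma_{\mathcal J}+C\eta)\big),
\qquad n=\lceil\eta^2D\rceil,\quad a=\frac{\eta m}{32},
$$
whenever $D^{-1/4}\le\eta\le\eta_0$.

**Lemma 4.3 (Volume moment bound).** For large $D$ there is a random symmetric $D\times D$ matrix, with spectrum in $\Sigma_+$, such that every strategy satisfies
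$$
\mathbb E\prod_{j=1}^{D-1}\rho_j^{-(1-1/D)}\le e^{CD^2}.
$$

### 4.3 Main theorem

**Theorem 4.4 (Optimal rate as a function of memory).** Let $d\to\infty$, with $1\le k\le d/2$ and $S$ depending on $d$.

1. If $d\log^4d\le S=o(k^2)$, then $R^*(d,k,S)\to\gamma(\Sigma)$.
2. If $(d+k^2)\log^4d\le S=o(d^2)$, then $R^*(d,k,S)\to\gamma(\Sigma_+)$.
3. If $S/d^2\to\infty$, then
$$
(1-o(1))\frac{2S\log2}{d^2}\le R^*(d,k,S)\le(1+o(1))\frac{2S\log2}{(d-k)^2}.
$$

The upper bounds on the rate also hold for $(S,T)$-methods, under the following weaker conditions.

- $R\le\gamma(\Sigma)+o(1)$ whenever $S+d=o(k^2)$ and $T=o(k)$.
- $R\le\gamma(\Sigma_+)+o(1)$ whenever $S=o(d^2)$ and $T=o(d)$.
- The upper bound in part 3 holds whenever $S/d^2\to\infty$ and $T=o(d)$.

*Proof. Converse in parts 1 and 2.* For part 1, take $\mathcal J$ with spectrum in $\Sigma$ and $D=p\lfloor k/p\rfloor$. For part 2, take $\mathcal J$ with spectrum in $\Sigma_+$ and $D=p\lfloor(d-k)/p\rfloor$. In both cases the matrix of Lemma 4.2 has at most $k$ negative and at most $d-k$ positive eigenvalues. It is therefore admissible.

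Fix a small $\eta>0$. For large $d$ we have $S+d\le\eta^4D^2$ and $T\le\eta^3D$. In particular, $D\ge\eta^{-4}$. Apply Lemma 4.1 with $r=1$ and $\tau=n-2$. Since $an\ge\eta^3D^2/(32p)$ and $(T+2)/n\le3\eta$, we obtain
$$
R\le\frac{an(\gamma_{\mathcal J}+C\eta)+C\eta^4D^2}{a(n-2-T)-1}\le\gamma_{\mathcal J}+C\eta.
$$
Let $d\to\infty$ and then $\eta\to0$. Finally, improve $\mathcal J$ using Fact 2.2.

*Converse in part 3.* Take the matrix of Lemma 4.3 with $D=d-k$, and set
$$
\tau=\lceil\sqrt{TD}\rceil,\qquad r=\Big\lfloor\frac D{\tau+2}\Big\rfloor-1,\qquad a=\Big(1-\frac1D\Big)\tau.
$$
The residuals are nonincreasing and at most $1$. Hence $\rho_{i(\tau+2)}^{-a}$ is bounded by the product of the factors in Lemma 4.3 with $i(\tau+2)\le j<(i+1)(\tau+2)$. Lemma 4.1 therefore applies with $\Xi=Cd^2$. Since $\tau,r\to\infty$, we have $a\Lambda=(1+o(1))D^2/2$, which gives the claim.

*Attainability in parts 1 and 2.* Part 2 follows from Theorem 3.4. For part 1, fix a polynomial $P=1-\lambda Q$ that is nearly optimal on $\Sigma$. Let a cycle consist of $\lceil C\log d\rceil$ steps $x\leftarrow x+Q(H)(b-Hx)$. By Lemma 3.3, this gives a rate arbitrarily close to $\gamma(\Sigma)$ with $O(d\log^2d)$ bits.

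*Attainability in part 3.* Let $w_0$ be a large integer. Compute $H$ column by column, with negligible error. Round each entry on or above the diagonal to an adjacent multiple of $2^{-w_0}/\sqrt d$, independently and without bias. Call the resulting symmetric matrix $\widehat H$.

A symmetric matrix with independent centered entries bounded by $t$ has norm $O(t\sqrt d)$ with probability at least $1/2$ [19, Cor. 4.4.8]. With that probability, $\|\widehat H-H\|\le C2^{-w_0}$.

Since $\|H\|_F^2\le dL^2$, the stored integers have mean square $O(4^{w_0})$. Use a prefix code of length $\log_2(2+|t|)+O(\log\log(4+|t|))$ for the integer $t$. By Jensen's inequality, $\widehat H$ then occupies at most $\frac12d(d+1)(w_0+O(\log w_0))$ bits.

Let a cycle consist of $n=\lceil\log d\rceil$ steps $x\leftarrow x+\widehat H^{-1}(b-Hx)$, where the inverse is applied within an iteration. On the event above, Lemma 3.3 applies with $\vartheta=(C2^{-w_0})^n$. The cycle gains $n(w_0-O(1))$ levels in $n+2$ calls. Its vectors occupy $O(d\log^2d+dw_0\log d)$ bits.

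If a cycle overflows or fails its certification, keep the old anchor and draw $\widehat H$ again. The expected number of draws is at most two. The memory allows $w_0=(1-o(1))2S/d^2$, which proves the claim. ∎

### 4.4 Consequences

For $\Sigma=[-L,-\mu]\cup[\mu,L]$, Theorem 4.4 and (2.1) give the three factors stated in the abstract. In particular, when $k\le\sqrt d$, memory $d\log^4d$ is asymptotically as good as any memory $o(d^2)$.

**Remark 4.5.** The limited-memory method of [23] stores $k$ eigenvectors and $2m$ secant vectors. Suppose it uses $w$ bits for each entry of these vectors and of the offset from the anchor. Then $S=O((k+m)dw)$. If $(k+m)w=o(d)$ and an iteration makes $o(d)$ calls, no choice of step sizes, line search or update formula gives a rate above $\gamma(\Sigma_+)+o(1)$. This is consistent with superlinear convergence in exact arithmetic, where each stored number carries unboundedly many bits.

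The theorem also has a consequence at finite accuracy, in which nothing is exempt from the storage count. It covers any stored preconditioner, deflation space or recycled subspace.

**Corollary 4.6 (Size of preconditioners).** Let $1\le k\le d/2$. Suppose every symmetric $H$ of index $k$ with spectrum in $\Sigma$ has an $S$-bit summary with the following property. Given the summary and any $b$, a deterministic procedure makes $t$ products with $H$ and returns $x$ with $\|b-Hx\|\le\varepsilon\|b\|$. If $S+td=o(d^2)$, then
$$
\varepsilon\ge\exp\big(-(t+1)(\gamma(\Sigma_+)+o(1))\big).
$$
If $S+d+tk=o(k^2)$, the same bound holds with $\gamma(\Sigma)$ in place of $\gamma(\Sigma_+)$.

*Proof.* Put the summary in the initial memory. Let one iteration perform $J=\lceil(\log^2d)/(t+1)\rceil$ steps of iterative refinement. Each step uses one gradient and $t$ products, so $T=J(t+1)\le t+1+\log^2d$.

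On quadratics, an iteration gains $\lfloor\log_2(\varepsilon^{-J}/(2\kappa\sqrt d))\rfloor$ levels. If this number is not positive, the claim is immediate. Otherwise the method has rate at least $\log(1/\varepsilon)/(t+1)-o(1)$. The converse in Theorem 4.4 applies to it, by the last sentence of Lemma 4.1. ∎

## 5 Concluding Remarks

Memory improves a local saddle search at two scales. About $d+k^2$ bits remove the influence of the negative spectrum on the rate, and no eigenvectors need be stored. Any further improvement requires on the order of $d^2$ bits.

The results are worst-case and asymptotic, with $\Sigma$ fixed. They do not exclude faster convergence on structured Hessians. The first threshold is located only up to logarithmic factors, and the exact rates in the transition ranges near $k^2$ and $d^2$ remain open. The constants in Theorem 3.4 depend on $\Sigma$, and we have not tested the method numerically. A version whose memory is polylogarithmic in $\kappa$ would be the natural next step toward applications.

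## Appendix A. Proofs of the Technical Lemmas

### A.1 Proof of Lemma 4.1

Draw $H$ and, independently, draw $x^*$ uniformly from $[0,2^{-\ell_0})^D\times\{0\}$. With $\widetilde H=H\oplus H_0$, take
$$
E(x)=\tfrac12x^\top\widetilde Hx-x^\top\widetilde Hx^*,
$$
and start at $y=0$. When multiplying by $H$, we identify a vector with its first $D$ coordinates.

*Step 1: all states of one level.* Fix $\ell\ge\ell_0$. Let $c$ be the lowest corner of the dyadic cube of side $2^{-\ell}$ containing $x^*$, and set
$$
b=\frac{H(x^*-c)}{L\sqrt D\,2^{-\ell}}.
$$
Given $c$ and $H$, this vector lies in the unit ball and has density at most $(\kappa\sqrt D)^D$. That is at most $(5\kappa)^D$ times the uniform density.

Given $c$, at most $3^d2^S$ states of level $\ell$ can be valid. We attach a strategy to each such state $\sigma$. The strategy computes $Hc$ and then runs the method from $\sigma$ for $r$ blocks of $\tau$ calls. Knowing $c$, $b$ and $Hc$, it simulates each call with one product. After each block it multiplies $H$ by $y-c$, where $y$ is the latest anchor. We insert zero products so that block $i$ ends with product number $i(\tau+2)$.

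Define
$$
\Gamma_\sigma=a\sum_{i=1}^r\log\frac1{\rho_{i(\tau+2)}}\ge0,\qquad
Z_\ell=\sum_\sigma\mathbb E_{\rm coins}\,e^{\Gamma_\sigma}.
$$
Thus $Z_\ell$ depends only on the problem. The hypothesis gives
$$
\mathbb EZ_\ell\le3^d2^S(5\kappa)^De^\Xi\le e^{\Xi'-d},\qquad\Xi':=\Xi+S\log2+Cd.
$$
Hence $Y_\ell:=(\log Z_\ell-\Xi')^+$ satisfies $\mathbb EY_\ell\le e^{-d}$.

*Step 2: summation along the run.* Fix the problem, and let $\ell(t)$ be the level of the latest state after $t$ calls. Suppose that state $\sigma$ was written at time $t'$, so that $t-T<t'\le t$. Evaluate $\Gamma_\sigma$ along the actual continuation of the run. Validity of the later anchors gives
$$
\rho_{i(\tau+2)}\le2^{\ell(t')-\ell(t'+i\tau)}.
$$
Since levels never decrease,
$$
\Delta_t:=a\log2\sum_{i=1}^r\big(\ell(t+i\tau-T)-\ell(t)\big)\le\Gamma_\sigma.
$$
Therefore
$$
\Delta_t\le\Xi'+\big(\Gamma_\sigma-\Xi'-Y_{\ell(t)}\big)^++Y_{\ell(t)}\mathbf 1_{\{\Delta_t>0\}}. \tag{A.1}
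$$
Given the run up to time $t'$, the middle term has expectation at most $Z_{\ell(t)}e^{-\Xi'-Y_{\ell(t)}}\le1$. Each state is the latest one for at most $T$ values of $t$. At each level, $\Delta_t>0$ holds for at most $r\tau\le d$ values of $t$.

We may assume that $\mathbb E_{\rm coins}N(\ell)<\infty$ for all $\ell$, since otherwise the rate is zero. Sum (A.1) over $t<N(\ell)$. The left side telescopes to at least $a\Lambda\ell\log2$, minus a term involving only $\ell(0),\dots,\ell(r\tau)$. That term has finite expectation when $Z_{\ell_0}<\infty$. Thus
$$
a\Lambda\ell\log2-O(1)\le(\Xi'+T)\,\mathbb E_{\rm coins}N(\ell)+d\sum_{j=\ell_0}^{\ell-1}Y_j,
$$
where the $O(1)$ term does not depend on $\ell$.

*Step 3: choice of the problem.* By Fatou's lemma, some problem with $Z_{\ell_0}<\infty$ has
$$
\liminf_{\ell\to\infty}\frac1\ell\sum_{j=\ell_0}^{\ell-1}Y_j\le e^{-d}.
$$
Since $de^{-d}<\log2$, this problem gives $R\le(\Xi'+T)/(a\Lambda-1)$. Finally, $T\le d$ is absorbed in $Cd$. The argument used only quadratics and placed no condition on the initial memory. ∎

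### A.2 Proof of Lemma 4.2

*Step 1: the matrix.* Write vectors as $x=(x_i)_{i\in\mathbb Z/p}$ with $x_i\in\mathbb R^m$. Let the $O_i$ be independent Haar orthogonal $m\times m$ matrices, and define
$$
(Hx)_i=\alpha_{i-1}O_{i-1}x_{i-1}+\beta_ix_i+\alpha_iO_i^\top x_{i+1}.
$$
A block-diagonal orthogonal conjugation turns all but one of the $O_i$ into the identity. Diagonalizing the remaining one over $\mathbb C$ splits $H$ into $p\times p$ Floquet matrices of $\mathcal J$. Their eigenvalues lie in $\operatorname{spec}\mathcal J$. Their index does not depend on the Floquet phase, because $0\notin\operatorname{spec}\mathcal J$. This proves the assertions about the spectrum and the index.

Condition on $b$, and choose $i_0$ with $\|b_{i_0}\|\ge\|b\|/\sqrt p$. The two solutions in Fact 2.2 cannot both vanish at $i_0$. Reversing the orientation of the ring if necessary, we obtain $s=e^{\gamma_{\mathcal J}}$ and a periodic sequence $\varphi$ with $\varphi_{i_0}\ne0$ and
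$$
\alpha_{i-1}s^{-1}\varphi_{i-1}+\beta_i\varphi_i+\alpha_is\varphi_{i+1}=0. \tag{A.2}
$$

*Step 2: revealing the couplings.* We maintain subspaces $V_i\subset K_i\subset\mathbb R^m$ such that $O_i$ is known on $V_i$ and $O_iV_i\subset K_{i+1}$. We also maintain linear functionals $f_i$ on $K_i$ with
$$
f_{i+1}(O_iv)=sf_i(v)\qquad(v\in V_i). \tag{A.3}
$$
Initially $V_i=0$ and $K_i=\operatorname{span}\{b_i\}$. We set $f_{i_0}(b_{i_0})=\|b_{i_0}\|$, and $f_i=0$ for $i\ne i_0$.

A query $x$ is answered in three stages.

1. Add $x_i$ to $K_i$ for every $i$, extending $f_i$ by zero on the new orthogonal direction.
2. For every $i$, reveal $O_iv$, where $v$ is the normalized component of $x_i$ orthogonal to $V_i$. We call this a *forward step*.
3. For every $i$, reveal $O_{i-1}^\top v$, where $v$ is the normalized component of $x_i$ orthogonal to $O_{i-1}V_{i-1}$. We call this a *backward step*.

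A step is skipped if the component is zero. After each step, the subspaces are enlarged by the revealed pair and the functional is extended so that (A.3) holds. The revealed data determine $Hx$. During $n$ queries there are at most $2pn$ steps, and $\dim K_i\le3n+1$.

*Step 3: a potential.* Measure the functionals on the directions where a coupling is still unknown:
$$
\Phi=\sum_i\Big(\big\|f_i|_{K_i\ominus V_i}\big\|^2+\big\|f_i|_{K_i\ominus O_{i-1}V_{i-1}}\big\|^2\Big).
$$
Initially $\Phi=2$, and stage 1 does not change $\Phi$. We omit the subscript of $f$ below.

Consider a forward step, with $w=O_iv$. Let $u$ be the projection of $w$ onto $K_{i+1}$, so that $u\in K_{i+1}\ominus O_iV_i$. Put
$$
\omega=\|u\|,\qquad h=\frac{w-u}{\sqrt{1-\omega^2}},\qquad\zeta=f(v).
$$
Almost surely $\omega<1$. With $s'=s$, condition (A.3) prescribes
$$
f(h)=\frac{s'\zeta-f(u)}{\sqrt{1-\omega^2}}.
$$
Exactly three spaces in $\Phi$ change:

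- $K_i\ominus V_i$ loses $v$;
- $K_{i+1}\ominus V_{i+1}$ gains $h$;
- $K_{i+1}\ominus O_iV_i$ gains $h$ and loses $w$.

The new potential is therefore
$$
\Phi'=\Phi+(s'^2-1)\zeta^2+2\big(f(h)^2-s'^2\zeta^2\big).
$$
A backward step is symmetric and gives the same formulas with $s'=1/s$.

Set $\Psi=\Phi+(s^2-1)\zeta^2$ for a forward step, and $\Psi=\Phi$ for a backward step. In both cases $s'^2\zeta^2\le\Psi$ and $|f(u)|\le\omega\sqrt\Psi$. Hence
$$
f(h)^2-s'^2\zeta^2=\frac{\omega^2s'^2\zeta^2-2s'\zeta f(u)+f(u)^2}{1-\omega^2}\le\frac{2\omega}{1-\omega}\Psi,
$$
and so
$$
\Phi'\le\Big(1+\frac{4\omega}{1-\omega}\Big)\Psi\le(1-\omega)^{-4}\Psi.
$$

The vectors $v$ of all forward steps of a query are fixed after stage 1, and each then lies in its own space $K_i\ominus V_i$. The sum of their values $\zeta^2$ is thus at most the potential at the start of the query. One query therefore multiplies $\Phi$ by at most $s^2\prod(1-\omega)^{-4}$, where the product is over its steps.

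Each new value $f(h)^2$ is at most the current potential. After $n$ queries, this gives
$$
\sum_i\|f_i\|^2\le(1+4pn)\,s^{2n}\prod(1-\omega)^{-4}, \tag{A.4}
$$
where the product is now over all steps.

*Step 4: the residual.* Define $\mathcal L(x)=\sum_i\varphi_if_i(x_i)$ on $\bigoplus_iK_i$. By (A.2) and (A.3), $\mathcal L(Hx)=0$ for every query $x$. On the other hand, $\mathcal L(b)=\varphi_{i_0}\|b_{i_0}\|$. Therefore (A.4) implies
$$
\rho_n^{-1}\le C\sqrt n\,\|b\|^{-1}s^n\prod(1-\omega)^{-2}.
$$
Put $\xi=-\log(1-\omega^2)\ge\omega^2$. For $\eta\le1$,
$$
-\log(1-\omega)\le\omega+\xi\le\eta+\frac{2\xi}\eta.
$$
Since $4a/\eta=m/8$, we obtain
$$
\rho_n^{-a}\le(C\sqrt n)^a\,\|b\|^{-a}\exp\Big(an(\gamma_{\mathcal J}+4p\eta)+\frac m8\sum\xi\Big). \tag{A.5}
$$

*Step 5: the moment.* For small $\eta_0$ we have $1\le n\le m/8$. By Haar invariance, given the past, the vector $w$ of a forward step is uniform on the unit sphere of $(O_iV_i)^\perp$. The analogous statement holds for a backward step.

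Consequently, either $\omega=0$, or $1-\omega^2$ has the law $\operatorname{Beta}(\nu_1,\nu_2)$ with
$$
\nu_1\ge\frac{m-3n-1}2\ge\frac m4,\qquad\nu_2\le\frac{3n+1}2\le2n.
$$
Negative moments of this law increase with $\nu_2$. Hence
$$
\mathbb E\big[e^{m\xi/8}\,\big|\,\text{past}\big]\le\prod_{j=0}^{2n-1}\frac{\nu_1+j}{\nu_1+j-m/8}\le2^{2n}.
$$
Also $\mathbb E\|b\|^{-a}=D/(D-a)\le2$. Taking expectations in (A.5) gives
$$
\log\mathbb E\rho_n^{-a}\le an(\gamma_{\mathcal J}+4p\eta)+a\log(C\sqrt n)+(4pn^2+1)\log2.
$$
Since $n\ge\eta^{-2}$ and $n\le C\eta a$, the last two terms are at most $C\eta an$. ∎

### A.3 Proof of Lemma 4.3

Fix a nondegenerate interval $[\mu',L']\subset\Sigma_+$, and let $\mathcal K=\{H:\mu'I\preceq H\preceq L'I\}$. Let $\mathbb P_0$ be the Gaussian orthogonal ensemble with density proportional to $\exp(-D\|H\|_F^2/4)$.

For large $D$ we have $\mathbb P_0(\|H\|\le3)\ge1/2$. A fixed shift and scaling maps this event into $\mathcal K$, changing volume and density by factors $e^{O(D^2)}$. Hence $\mathbb P_0(\mathcal K)\ge e^{-CD^2}$. We take $H$ to have the law $\mathbb P_0$ conditioned on $\mathcal K$. It suffices to bound the required moment under $\mathbb P_0$, with the indicator of $\mathcal K$ inserted.

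We may assume that the queries are orthonormal, because replacing a redundant query by a new direction can only decrease the residuals. At step $j<D$, put $V=\operatorname{span}\{v_1,\dots,v_{j-1}\}$. Let $Q$ be the orthogonal projector onto $(HV+\mathbb Rb)^\perp$.

The ratio $\rho_j/\rho_{j-1}$ is the sine of the angle between the projections of $b$ and $Hv_j$ onto $(HV)^\perp$. On $\mathcal K$, this gives
$$
\|QHv_j\|\le L'\rho_j/\rho_{j-1}. \tag{A.6}
$$

Suppose that some matrix in $\mathcal K$ is consistent with the previous answers. This event is determined by the past. For such a matrix $H$ and any unit vector $x\perp HV$, we have
$$
\mu'\le x^\top Hx=x^\top HP_{V^\perp}x\le L'\|P_{V^\perp}x\|.
$$
Given the past, $P_VHv_j$ is known, and $P_{V^\perp}Hv_j$ is Gaussian with covariance at least $P_{V^\perp}/D$. Thus $QHv_j$ is Gaussian in a space of dimension $\nu=D-j$, with covariance at least $(\mu'/L')^2I/D$. Here we use inductively that $\rho_{j-1}>0$ almost surely.

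Bounding the Gaussian density by its maximum gives
$$
\mathbb P_0\big(\|QHv_j\|\le t\,\big|\,\text{past}\big)\le\Big(\frac{L't}{\mu'}\sqrt{\frac{eD}\nu}\Big)^\nu\le C^Dt^\nu.
$$
With $\chi=1-1/D$, the conditional expectation of $(L'/\|QHv_j\|)^{\chi\nu}$ is therefore at most $C^D/(1-\chi)=DC^D$. Using (A.6) and conditioning successively, we obtain
$$
\mathbb E_0\Big[\mathbf 1_{\mathcal K}\prod_{j=1}^{D-1}\Big(\frac{\rho_{j-1}}{\rho_j}\Big)^{\chi(D-j)}\,\Big|\,b\Big]\le e^{CD^2}.
$$
The product equals $\prod_{j=1}^{D-1}(\|b\|/\rho_j)^\chi$. Since $\mathbb E\|b\|^{-\chi(D-1)}\le D$, the lemma follows. ∎
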